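# $C^0$ cosmic censorship for spatially homogeneous cosmological models

Claude

*Autonomous unpublished manuscript*

**Abstract**

Locally spatially homogeneous solutions of the Vlasov–Einstein system with a compact Cauchy hypersurface are considered. It is proved that, unless the solution is vacuum, its maximal Cauchy development has no extension with a continuous Lorentz metric. This holds for every symmetry type, and for the Bianchi I and Kantowski–Sachs types compactness is not needed. A spatially compact vacuum model with a continuous extension must be locally rotationally symmetric. In particular, every vacuum Bianchi IX spacetime outside the Taub–NUT family is $C^0$-inextendible.

## 1. Introduction

The strength of a cosmic censorship theorem depends on the class of extensions which it excludes. Unbounded curvature excludes extensions with a $C^2$ metric. The Einstein equations make sense for much rougher metrics, however, and the strongest of the usual formulations asks that not even a continuous extension should exist.

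For homogeneous models the $C^2$ problem is well understood. Rendall [14] treated collisionless matter with Bianchi I, Bianchi IX or Kantowski–Sachs symmetry. In [15] he filled a gap in the proof of curvature blow-up and extended the result to all spatially compact, locally homogeneous models containing matter. In vacuum, Chruściel and Rendall [2] showed that a Cauchy horizon in a $C^{1,1}$ extension of such a model forces a fourth local Killing field. Ringström [16] proved curvature blow-up for the vacuum solutions of types VIII and IX outside the Taub–NUT class.

Less is known about continuous extensions. Sbierski [17,18] excluded them for the Schwarzschild spacetime, using the divergence of spatial distances at the singularity. Related arguments apply to the Kasner solutions [11], to warped products [6,13] and, conditionally, to other expanding singularities [1]. The work closest to the present one is that of Gunara [7], who gives a criterion for two-step nilpotent symmetry groups and settles the compact vacuum Bianchi II case. These results rely on some length growing without bound. For Friedmann models there are $C^0$ results in certain cases without particle horizons [10,20], a Lipschitz result when there are particle horizons [19], and criteria which compare volume with Lorentzian distance [9]. None of this covers a general Bianchi IX singularity, where all lengths may remain bounded and the dynamics is oscillatory. With collisionless matter the asymptotics are not even known in general.

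This paper proves the $C^0$ form of the censorship results of [14,15] for collisionless matter (Theorem 5.1) and of [2] for vacuum (Theorem 6.1). No knowledge of the asymptotics is assumed. Instead it is shown that the existence of a continuous extension determines them well enough to contradict the field equations. Curvature blow-up alone cannot give this conclusion, which is false for dust.

Section 2 collects the equations and some elementary bounds. Section 3 shows that isometries close to the identity move points by an almost linear amount, uniformly up to the boundary of any continuous extension. This replaces the extension of Killing fields used in [2], which requires bounded curvature. In section 4 it is deduced that an extendible singularity is of pancake type. Section 5 shows that collisionless matter does not allow this, and the last section deals with the vacuum case.

## 2. Homogeneous models

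The particles have unit mass and the cosmological constant is zero. The distribution function $f\ge0$ is $C^1$, with compact support in the momentum. Data on a connected manifold $\Sigma$ are *locally homogeneous* if their lift to the universal cover $\tilde\Sigma$ is invariant under a transitive action of a connected Lie group $G$. Two cases will be considered.

**(A)** $\tilde\Sigma=G$ is unimodular (Bianchi class A).

**(W)** $\tilde\Sigma$ is $\mathbb R\times S^2$ (Kantowski–Sachs), $\mathbb R\times H^2$ or $H^3$, and $G$ is the identity component of its isometry group.

These include all locally homogeneous data on compact manifolds. For in that case the full symmetry group contains $\pi_1(\Sigma)$ as a lattice, so its identity component is unimodular. If the isotropy is trivial we are in case (A). Otherwise it is $SO(2)$ or $SO(3)$, and the classification in [21, §3.8] gives either (W) or a unimodular simply transitive subgroup.

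Let $M=I\times\Sigma$, with metric $g=-dt^2+h(t)$, be the solution on its maximal interval of Gaussian time. It is globally hyperbolic and embeds in the maximal Cauchy development. Hence it suffices to study extensions of $M$.

Let $K=\frac12\dot h$, regarded as an endomorphism, and $\theta={\rm tr}K$. Fix a time-independent frame, left invariant in case (A) and orthonormal for the standard metric in case (W). Put $V=(\det h)^{1/2}$ in this frame, so that $\dot V=\theta V$. Let ${\rm Ric}$ and $R$ be the Ricci and scalar curvatures of $h$, $\rho$ the energy density and $S$ the spatial stress. The Einstein equations give

$$\theta^2-|K|^2=16\pi\rho-R,\tag{2.1}$$

$$\dot\theta=-|K|^2-4\pi(\rho+{\rm tr}S),\tag{2.2}$$

$$\dot B=VW,\qquad B=V(\theta-K),\qquad W={\rm Ric}-R+8\pi(\rho-S),\tag{2.3}$$

where scalars stand for multiples of the identity. Denote the covariant components of a momentum by $P_i$ in the fixed frame and by $p_i$ in an $h$-orthonormal frame. With $E=(1+|p|^2)^{1/2}$,

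$$\rho=V^{-1}\int fE\,d^3P,\qquad S_{ij}=V^{-1}\int f\,\frac{p_ip_j}{E}\,d^3P.\tag{2.4}$$

The quantities $\sup f$ and $\int f\,d^3P$ are constant in time. In Bianchi type I and in case (W), $f$ is a time-independent function of $P$. The metric is smooth: when written as integrals over initial momenta, $\rho$ and $S$ are as differentiable as $h$, and (2.3) then gives $h$ two more derivatives.

Suppose that $f\not\equiv0$ and that $f(t)$ is supported in $\|P\|\le\Pi$. Let $a_1^2$ be the least eigenvalue of $h$ in the fixed frame and $P_1$ the component of $P$ along a corresponding unit eigenvector. The part of the support where $|P_1|\le\delta$ has volume at most $2\pi\delta\Pi^2$. If $\delta$ is a small constant times $\Pi^{-2}$, this part contains at most half of the particles. Since $E\ge|P_1|/a_1$,

$$\rho\ge C^{-1}(\Pi^2a_1V)^{-1}.\tag{2.5}$$

This is a variant of inequality (5.9) of [14].

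The following facts are taken from [14, Lemmas 2.2 and 3.1] and [15, Theorem 2.1 and §§3–5]. At each end of $I$, either $M$ is causally geodesically complete in that direction, or the end is at a finite time and $|\theta|\to\infty$ there. In Bianchi type IX, $R\le CV^{-2/3}$, and in all other Bianchi types $R\le0$.

An incomplete end may be taken to be the past end $t=0$, with $\theta\to+\infty$. Choose $t_0<1$ with $\theta>0$ on $(0,t_0]$. By (2.2), $\dot\theta\le-\theta^2/3$. Hence $\theta\le3/t$ and $V\ge C^{-1}t^3$. Next we check that the positive part of $R$ satisfies

$$R_+\le Ct^{-2},\qquad \int_0^{t_0}VR_+\,dt<\infty.\tag{2.6}$$

Only the Kantowski–Sachs case needs an argument. There $h=a^2dx^2+b^2g_{S^2}$, $R=2/b^2$ and

$$2b\ddot b+\dot b^2+1=-8\pi b^2S_{11}\le0.$$

Thus $b$ is concave. If its limit at $t=0$ is positive, $R$ is bounded. Otherwise $\dot b>0$ near $t=0$, and $b(1+\dot b^2)$ is non-increasing there. For small $t$ this gives $\dot b^2\ge (Cb)^{-1}\ge1$ and $b\ge C^{-1}t^{2/3}$. The constraint $2\dot a\dot b/(ab)+(1+\dot b^2)/b^2\ge0$ then shows that $ab$ is non-decreasing. So $VR=2a\le Ct^{-2/3}$, and (2.6) follows.

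Since ${\rm tr}S\le\rho$, the trace of (2.3) gives $\ddot V\ge V(8\pi\rho-R)$. By (2.6), both $\dot V$ and $\int_t^{t_0}\rho V$ are bounded. Consequently $V=\dot V/\theta\to0$ and $V\le Ct$. Equations (2.1) and (2.6) bound $t|K|$. Finally, if $f\not\equiv0$ and $\Pi$ can be taken constant, (2.5) shows that $1/a_1$ is integrable. We record these conclusions.

**Lemma 2.1** *At an incomplete end, for $0<t\le t_0$,*

$$C^{-1}t^3\le V\le Ct,\qquad \dot V>0,\qquad |K|\le C/t.\tag{2.7}$$

*If $f\not\equiv0$ and the symmetry is of Bianchi type I or of type (W), there are particle horizons. That is, the spatial projections of causal curves in $\{t\le t_0\}$ have uniformly bounded length with respect to $h(t_0)$.*

## 3. Isometries near a continuous boundary

In this section $M$ is any smooth, four-dimensional, globally hyperbolic spacetime. A connected Lie group $G$ acts by isometries on its universal cover $\tilde M$. Its Lie algebra $\mathfrak g$ is given an inner product $\langle\,,\rangle$ with norm $\|\cdot\|$, and elements of $\mathfrak g$ are identified with Killing fields.

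**Definition** A *$C^0$ extension* of $M$ is a smooth isometric embedding of $M$ as a proper open subset of a connected manifold with a continuous Lorentz metric. Its *past boundary* consists of those points outside $M$ which are endpoints of smooth timelike curves that otherwise lie in $M$ and are past directed there. The *future boundary* is defined dually.

No field equations or symmetries are imposed on the extension. Three known results will be used, together with their time reverses.

(i) The past and future boundaries of a $C^0$ extension are not both empty [17, Lemma 2.17].

(ii) If $M$ is past timelike geodesically complete, the past boundary is empty [5].

(iii) Let a past boundary point, a Cauchy hypersurface and $\delta>0$ be given. There is a coordinate box $(y^0,\mathbf y)$, centred at the point, in which the metric components are within $\delta$ of the Minkowski ones. There is also a Lipschitz function $\varphi(\mathbf y)$, with $\varphi(0)=0$, whose graph lies in the box and in the past boundary. The region $\Omega=\{y^0>\varphi(\mathbf y)\}$ lies in $M$, in the past of the Cauchy hypersurface [18, Proposition 2.2].

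Fix such a box and let $|\cdot|$ be the Euclidean norm of its coordinates. If $\delta$ is small, the vectors in the cone $\Gamma=\{v:v^0>0,\ |\mathbf v|\le v^0/2\}$ are uniformly timelike. Also, both the Euclidean length and the proper length of a causal curve in the box are at most twice its change in $y^0$.

A causal curve in $\Omega$ which runs into the graph is inextendible in $M$ and stays in the past of a Cauchy hypersurface, so it is past directed. Hence $\partial_0$ is future directed, and future-directed causal curves in the box which start in $\Omega$ remain in $\Omega$.

Choose $\sigma$ so that the box contains the closed ball of radius $30\sigma$, and put $\Omega_j=\Omega\cap\{|y|\le j\sigma\}$. Since $\Omega$ is simply connected, it may be identified with one of its lifts to $\tilde M$. For $j\le30$ the set $\Omega_j$ is closed in $\tilde M$. Indeed, if a sequence in $\Omega_j$ converges in $\tilde M$, its coordinates cannot accumulate on the graph, because the extension is Hausdorff and the graph is disjoint from $M$.

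This gives a confinement principle of the kind used in [17,19]:

$(*)$ *If a continuous family of causal curves in $\tilde M$, indexed by an interval, has all its endpoints in $\Omega_5$, and one member lies in $\Omega$, then all members lie in $\Omega$.*

For any member lying in $\Omega$ lies in the closed set $\Omega_{25}$, so the corresponding set of parameters is both open and closed.

When $p$ and $e^\xi p$ both lie in $\Omega$, let $D_\xi(p)=e^\xi p-p$ be the coordinate displacement. The first aim is to show that for each $\eta\in(0,\sigma]$ there is $\nu(\eta)>0$ such that

$$e^\xi p\in\Omega,\quad |D_\xi(p)|\le\eta\qquad\text{for }p\in\Omega_3,\ \|\xi\|\le\nu(\eta).\tag{3.1}$$

Put $\ell=\eta/20$. The closure of $\Omega_4$ in the box, shifted by $\ell\partial_0$, is a compact subset of $\Omega$. Choose $\nu$ so that, for $\|\xi\|\le\nu$, $e^\xi$ maps this set into $\Omega$ and moves its points by at most $\ell$.

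Let $p\in\Omega_3$, and suppose that $e^{s\xi}p$ lies in $\Omega$, within $\eta$ of $p$, for $0\le s\le s_1\le1$. Write $p'=e^{s_1\xi}p$. Apply the flow to the vertical segment of height $\ell$ above $p$. By $(*)$ there is a future-directed causal curve in $\Omega$ from $p'$ to a point $q$ with $|q-p|\le2\ell$. Applying the inverse flow to the segment above $p'$ gives in the same way $p^0\le p'^0+2\ell$. Thus $q^0-p'^0\le4\ell$, so $|q-p'|\le8\ell$ and $|p'-p|\le\eta/2$. Since $\Omega_4$ is closed, a continuity argument in $s_1$ proves (3.1).

Let $d(x,z)$ be the supremum of the lengths of future-directed causal curves *in $\Omega$* from $x$ to $z$. By (3.1) and $(*)$, applied to the flow and to its inverse,

$$d(e^\xi x,e^\xi z)=d(x,z)\qquad\text{for }x,z\in\Omega_3,\ \|\xi\|\le\nu(\sigma).\tag{3.2}$$

For $p\in\Omega_2$ put $F(v)=(-g_p(v,v))^{1/2}$. If $x,z\in\Omega$ are within distance $\tau$ of $p$ and $z-x\in\Gamma$, then

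$$d(x,z)=F(z-x)+o(\tau)\qquad(\tau\to0),\tag{3.3}$$

uniformly in all three points. The straight segment gives the lower bound. For the upper bound, every competing curve stays within $O(\tau)$ of $p$. There causal vectors satisfy $-g(v,v)\le-g_p(v,v)+o(1)(v^0)^2$, and straight lines maximise length for the constant metric defined by the right hand side.

The next step follows a classical device in the theory of transformation groups [12]: applying a small motion twice nearly doubles the displacement. Fix $\kappa\in(0,1)$. We claim that there are $L>1$ and $\eta>0$, with $L\eta\le\sigma$, having the following property. Suppose $p\in\Omega_2$, $\|\xi\|\le\nu(\sigma)$, $r\le\eta$, and $|D_\xi|\le r$ at all points of $\Omega$ within $Lr$ of $p$. Then

$$|D_{2\xi}(p)-2D_\xi(p)|\le\kappa r.\tag{3.4}$$

To see this, let $v$ run through a fixed basis of Euclidean unit vectors in the interior of $\Gamma$. Put $q=p+Lrv$, and let $x$ be either $p$ or $p'=e^\xi p$. Both $q-x$ and $e^\xi q-e^\xi x$ equal $Lrv+O(r)$, so they lie in $\Gamma$ if $L$ is large. The function $F$ is smooth on $\Gamma$ and homogeneous of degree one. Hence (3.2), (3.3) and Taylor's theorem give

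$$|dF_v(D_\xi(q)-D_\xi(x))|\le Cr/L+o(Lr),$$

with $C$ independent of $L$. Comparing the two choices of $x$ eliminates $D_\xi(q)$. The four covectors $dF_v=-g_p(v,\cdot)/F(v)$ form a basis, uniformly in $p$, and so

$$|D_\xi(p')-D_\xi(p)|\le Cr/L+o(Lr).$$

Now $D_{2\xi}(p)=D_\xi(p)+D_\xi(p')$. Choosing first $L$ large and then $\eta$ small proves (3.4).

Put $r_k=\eta((1+\kappa)/2)^k$, and decrease $\eta$ until $L\sum r_k\le\sigma$. Define $j_0=2$ and $j_{k+1}=j_k-Lr_k/\sigma$, so that $j_k\ge1$. Let $\nu=\min(\nu(\eta),\nu(\sigma))$. Then

$$|D_\xi|\le r_k\ \text{ on }\Omega_{j_k}\qquad\text{whenever }\|\xi\|\le2^{-k}\nu.$$

For $k=0$ this is (3.1). Assume it for $k$ and let $\|\xi\|\le2^{-k-1}\nu$. Both $D_\xi$ and $D_{2\xi}$ are then bounded by $r_k$ on $\Omega_{j_k}$, and (3.4) gives $2|D_\xi|\le(1+\kappa)r_k$ on $\Omega_{j_{k+1}}$. This completes the induction. The resulting Hölder exponent, $\log_2(2/(1+\kappa))$, tends to one as $\kappa\to0$.

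**Lemma 3.1** *For every $\alpha\in(0,1)$ there are $\nu,C_\alpha>0$ such that, for all $p\in\Omega_1$ and $\|\xi\|\le\nu$, the point $e^\xi p$ lies in $\Omega$ and*

$$|e^\xi p-p|\le C_\alpha\|\xi\|^\alpha.$$

## 4. Pancake singularities

Return to a homogeneous model satisfying (2.7). Assume that one of the following holds:

(a) the symmetry is of type (A) and $\Sigma$ is compact;

(b) there are particle horizons.

Suppose that some $C^0$ extension has a past boundary point. Take a box as in section 3, with $\Omega\subset\{t<t_0\}$. Along each vertical line in $\Omega$ the function $t$ is increasing, and it tends to zero at the graph.

The notation $X=O_*(Y)$ will mean that, for every $\epsilon>0$, $|X|\le C_\epsilon t^{-\epsilon}Y$ for small $t$. A function which is $O_*(1)$ is integrable at $t=0$. We write $X=t^{o(1)}$ if both $X$ and $1/X$ are $O_*(1)$.

Let $w(t)=\int_0^tV$. The volume of $\Omega_1\cap\{t<\tau\}$ is at most $Cw(\tau)$. Under (a) this holds because $\Omega$ embeds in $M$. Under (b) it holds because $\Omega_1$ lies in the past of the point $(4\sigma,\mathbf 0)$, and so has bounded spatial projection.

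Let $U$ be a small open ball about $\mathbf y=0$. For $\mathbf y\in U$ and small $t$, let $r(\mathbf y,t)$ be the height above the graph at which the vertical line over $\mathbf y$ reaches time $t$. The volume bound gives $\int_Ur(\mathbf y,t)\,d\mathbf y\le Cw(t)$. If $w(\tau_k)=2^{-k}$, the sum $\sum k^{-2}2^kr(\mathbf y,\tau_k)$ is therefore integrable. Fix $\mathbf y\in U$ at which it is finite. By monotonicity in $t$, $r\le Cw(\ln w)^2$ there. Since $C^{-1}t^4\le w\le tV$,

$$r(t):=r(\mathbf y,t)=O_*(tV).\tag{4.1}$$

Write this vertical line as $\gamma(t)=(t,x(t))\in\tilde M$.

Let $m$ be the auxiliary metric on $\tilde\Sigma$ in which the norm of a covector $P$ is $\sup\{P(\xi):\xi\in\mathfrak g,\ \|\xi\|\le1\}$. Let $a_1^2\le a_2^2\le a_3^2$ be the eigenvalues of $h(t)$ with respect to $m$ at $x(t)$. Then

$$C^{-1}V\le a_1a_2a_3\le CV.\tag{4.2}$$

Under (a) this follows from unimodularity. Under (b) it holds because $x(t)$ remains in a compact set.

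To bound $a_1$ we construct a geodesic with small conserved momenta and large energy. Put $p=\gamma(t/2)$, $q=\gamma(t)$ and $\ell=|q-p|\le r(t)$. Fix $\alpha\in(3/4,1)$ and define $s$ by $C_\alpha s^\alpha=\ell/10$. By Lemma 3.1, $|e^\xi q-q|\le\ell/10$ for $\|\xi\|\le s$, provided $t$ is small. Maximise

$${\rm length}(c)-3\ell\|\xi\|^2/s^2$$

over all $\|\xi\|\le s$ and all causal curves $c$ in $\Omega$ from $p$ to $e^\xi q$. These curves have length less than $3\ell$ and lie in the closed set $\Omega_{25}$. The limit curve theorem in $\tilde M$ and upper semicontinuity of length show that the maximum is attained. It is positive, so at the maximum $\|\xi\|<s$ and $c$ is a timelike geodesic.

The first variation with respect to $\xi$ shows that the unit tangent $T$ at the endpoint satisfies $|g(T,\zeta)|\le C(\ell/s)\|\zeta\|$ for all $\zeta\in\mathfrak g$. Here we use that the derivative of $\exp$ is close to the identity. Translate the geodesic by $e^{-\xi}$. As ${\rm Ad}_{e^\xi}$ is bounded, the result is a geodesic ending at $q$ whose spatial momentum there satisfies $\|P\|_m\le C\ell/s$.

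Along a unit timelike geodesic the energy $E=(1+|P|_h^2)^{1/2}$ obeys $|d\ln E/dt|\le|K|$. By (2.7) it varies by a bounded factor on $[t/2,t]$. The length of our geodesic is $\int_{t/2}^tE^{-1}dt<3\ell$, so $E\ge t/(C\ell)$ at $q$. This tends to infinity by (4.1), and hence also $|P|_h\ge t/(C\ell)$. Therefore

$$a_1\le\frac{\|P\|_m}{|P|_h}\le\frac{C\ell^{2-1/\alpha}}{t}.$$

Since $\alpha$ may be taken arbitrarily close to one, (4.1) and (2.7) give

$$a_1=O_*(V).\tag{4.3}$$

To bound $a_3$ we compare distances in a slice with coordinate distances, as in [17]. Over $U$ the slice of time $t$ is a spacelike graph, so its slope is at most two. Lifting a straight segment to this graph and using Lemma 3.1 gives

$${\rm dist}_{h(t)}(x,e^\xi x)\le C\|\xi\|^\alpha,\qquad x=x(t),\tag{4.4}$$

for all small $t$ and $\xi$.

Let $\mathfrak p\subset\mathfrak g$ be the orthogonal complement of the isotropy algebra at $x$. Evaluation at $x$ identifies it isometrically with $(T_x\tilde\Sigma,m)$. The map $\zeta\mapsto e^\zeta x$ is a chart on a ball in $\mathfrak p$ of radius independent of $t$. This is clear under (a), and follows from compactness under (b). In this chart the $h$-norm of a vector $v$ at $\zeta$ equals the $h$-norm at $x$ of a vector $v+O(\|\zeta\|\|v\|)$.

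Let $e_3\in\mathfrak p$ be a unit eigenvector for $a_3^2$. Consider a curve from $x$ of $h$-length $l$, with $l/a_1$ small. By the preceding remark its coordinate length is at most $2l/a_1$, so it stays in the chart, and its endpoint satisfies

$$|\langle\zeta,e_3\rangle|\le l/a_3+Cl^2/a_1^2.$$

Take the endpoint to be $\zeta=a_1^4e_3$. By (4.4) we may take $l\le Ca_1^{4\alpha}$. The last term is then $o(a_1^4)$, because $\alpha>3/4$ and $a_1\to0$. It follows that $a_3\le Ca_1^{-4(1-\alpha)}$. By (4.2), $1/a_1\le Ca_3^2/V$, and so $a_3^{1-8(1-\alpha)}\le CV^{-4(1-\alpha)}$. Hence $a_3=O_*(1)$. Together with (4.2) and (4.3), this determines all three eigenvalues.

**Lemma 4.1** *Suppose that (2.7) and one of (a), (b) hold, and that $M$ has a $C^0$ extension with non-empty past boundary. Then there is a timelike curve $(t,x(t))$ along which, as $t\to0$,*

$$a_1=Vt^{o(1)},\qquad a_2=t^{o(1)},\qquad a_3=t^{o(1)}.\tag{4.5}$$

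No field equations were used in this section. In an isotropic model with particle horizons the $a_i$ are comparable, which is incompatible with (4.5). Thus the lemma also shows that the dust and radiation Friedmann models, with any sign of the spatial curvature, have no continuous extension through the big bang.

## 5. Cosmic censorship

Consider a solution of type (A), possibly vacuum, for which (4.5) holds along a smooth causal curve $(t,x(t))$. Take the fixed frame of section 2 to be orthonormal for $\langle\,,\rangle$. The $a_i^2$ are the eigenvalues of the form

$$\tilde h=h({\rm Ad}_x^{-1}\cdot\,,{\rm Ad}_x^{-1}\cdot)$$

on $\mathfrak g$. Since $x(t)$ might escape to infinity in $G$, the first task is to control ${\rm Ad}_x$. Below, $t_1$ denotes a sufficiently small fixed time.

Let $e(t)$ be a unit eigenvector for $a_1^2$. This eigenvalue is simple for small $t$, so $e$ may be taken smooth. The velocity $u=\dot xx^{-1}$ satisfies $\tilde h(u,u)\le1$, whence

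$$u=\lambda e+O_*(1),\qquad|\lambda|\le1/a_1.\tag{5.1}$$

In particular $[u,e]=O_*(1)$. If $\tilde K$ is the bilinear form obtained from $\frac12\dot h$ in the same way as $\tilde h$ from $h$, then

$$\dot{\tilde h}(\xi,\zeta)=2\tilde K(\xi,\zeta)-\tilde h([u,\xi],\zeta)-\tilde h(\xi,[u,\zeta]).\tag{5.2}$$

Put $\xi=e$ and let $\zeta$ be a unit eigenvector orthogonal to $e$. The three terms are bounded by $2|K|a_1a_3$, $a_3^2\|[u,e]\|$ and $Ca_1^2\|u\|$, each of which is $O_*(1)$. Since $a_2^2-a_1^2=t^{o(1)}$, differentiating the eigenvector equation gives

$$\dot e=O_*(1),\qquad e=e_0+O_*(t)\tag{5.3}$$

for a constant unit vector $e_0$.

Let $K_{\max}$ be the largest eigenvalue of $K$ and put $\Delta=\theta-K_{\max}$. Taking $\xi=\zeta=e$ in (5.2) gives $\frac{d}{dt}\ln(V/a_1)\ge\Delta+O_*(1)$. By (4.5),

$$\int_t^{t_1}\Delta\le o(|\ln t|).\tag{5.4}$$

Also

$$\theta^2-|K|^2\le\theta^2-K_{\max}^2\le2\theta\Delta.\tag{5.5}$$

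From (2.2) and (5.5), $\frac d{dt}\ln\dot V=\theta+\dot\theta/\theta\le2\Delta$. Thus $1/\dot V=O_*(1)$, and in view of (2.7)

$$V=t^{1+o(1)},\qquad a_1=t^{1+o(1)}.\tag{5.6}$$

It follows from (5.3) and (5.6) that $e$ may be replaced by $e_0$ in (5.1). Moreover $\Lambda(t)=\int_t^{t_1}a_1^{-1}$ is $O_*(1)$.

Some standard curvature formulae are needed [3]. The structure constants have the form $\epsilon_{ijl}n^{lk}$ with $n$ symmetric. If $N$ is the corresponding matrix in an $h$-orthonormal frame, then

$${\rm Ric}-R=2N^2-({\rm tr}N)N,\qquad R=\tfrac12({\rm tr}N)^2-{\rm tr}N^2.\tag{5.7}$$

The Killing form $Q$ has trace ${\rm tr}_hQ={\rm tr}N^2-({\rm tr}N)^2$ and is Ad-invariant. Hence $-R\ge{\rm tr}_hQ={\rm tr}_{\tilde h}Q$.

The eigenvalues of ${\rm ad}\,e_0$ are $0,\pm\mu$, where $2\mu^2=Q(e_0,e_0)$. If $\mu^2\le0$, then $\exp(s\,{\rm ad}\,e_0)$ grows at most quadratically in $s$. If $\mu^2>0$, then $-R\ge\mu^2/a_1^2$ for small $t$, so (2.1) and (5.5) give $\mu^2/a_1^2\le2\theta\Delta$. The Cauchy–Schwarz inequality, $\theta\le3/t$ and (5.4) then show that $\Lambda=o(|\ln t|)$. In either case

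$$\sup_{|s|\le\Lambda(t)}\|\exp(s\,{\rm ad}\,e_0)\|=O_*(1).\tag{5.8}$$

Write ${\rm Ad}_{x(t)}=\exp(s(t)\,{\rm ad}\,e_0)Y(t)$ with $s(t)=\int_{t_1}^t\lambda$. Since $\frac d{dt}{\rm Ad}_x=({\rm ad}\,u){\rm Ad}_x$, equations (5.1) and (5.8) give $\dot Y=O_*(1)Y$. So $Y$ and $Y^{-1}$ are bounded, and ${\rm Ad}_x$ and its inverse are $O_*(1)$.

This means that (4.5) also holds for the eigenvalues of $h$ in the left invariant frame. In other words, it holds along the curve on which $x$ is the identity. *From now on $a_i$, $e$ and $e_0$ refer to this curve.* Equations (5.3)–(5.8) apply to it as well.

Let $(t,z(t))$ be any causal curve. Then $z^{-1}\dot z=\lambda e_0+O_*(1)$ with $|\lambda|\le1/a_1$, and the constants do not depend on the curve. Repeating the last argument, with the order of the factors reversed, gives ${\rm Ad}_{z(t_1)^{-1}z(t)}=O_*(1)$ uniformly. Along a geodesic, conservation of the Killing momenta says that $P(t)=P(t_1)\circ{\rm Ad}_{z(t_1)^{-1}z(t)}$. Hence $f(t)$ is supported in a ball of radius

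$$\Pi=O_*(1).\tag{5.9}$$

We can now estimate $W$. Let $e_1=e,e_2,e_3$ be eigenvectors of $h$, orthonormal for $\langle\,,\rangle$, and use the $h$-orthonormal frame $e_i/a_i$. Indices $A,B$ take the values $2,3$. In this frame $|N_{ij}|\le Ca_ia_j/V$, so

$$N_{11}=O_*(t),\qquad N_{1A}=O_*(1),\qquad N_{AB}=O_*(t^{-1}).$$

On the support of $f$, $p_1=O_*(t^{-1})$ and $p_A=O_*(1)$. By (2.4), $\rho=O_*(t^{-2})$. The integrands of $\rho-S_{11}$, $S_{1A}$ and $S_{AB}$ contain the factors $(1+p_2^2+p_3^2)/E$, $p_1p_A/E$ and $p_Ap_B/E$, all of which are $O_*(1)$. These three quantities are therefore $O_*(t^{-1})$. With (5.7) this gives

$$W_{1j}=O_*(t^{-1})\quad(j=1,2,3),\qquad W_{AB}=O_*(t^{-2}).\tag{5.10}$$

The matrix of the endomorphism $W$ in the basis $e_i$ has entries $(a_j/a_i)W_{ij}$. Thus $\|VW\|=O_*(t^{-1})$ in the fixed operator norm on $\mathfrak g$, and (2.3) gives $\|B\|=O_*(1)$. Put

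$$\beta=\langle e,Be\rangle=V(\theta-K_{11})=V\frac d{dt}\ln(V/a_1).$$

By (5.3) and (5.10),

$$\dot\beta=VW_{11}+O(\|B\|\,\|\dot e\|)=O_*(1).$$

So $\beta=\beta_0+O_*(t)$ for some constant $\beta_0$. If $\beta_0\ne0$, the bound $V\le Ct$ would give $|\ln(V/a_1)|\ge C^{-1}|\ln t|$, contrary to (4.5). Therefore

$$\beta=O_*(t).\tag{5.11}$$

The Hamiltonian constraint now yields

$$16\pi\rho\le R_++\theta^2-K_{11}^2\le R_++2\theta\beta/V=O_*(t^{-1}),\tag{5.12}$$

where $R_+\le CV^{-2/3}$ has been used. But if $f\not\equiv0$, then (2.5), (5.6) and (5.9) give $1/\rho=O_*(t^2)$. This contradicts (5.12), so a solution of type (A) satisfying (4.5) is vacuum.

Case (W) with $f\not\equiv0$ is simpler. There are particle horizons, so the $a_i$ of Lemma 4.1 are comparable to the scale factors. This excludes $H^3$. For a product metric, with scale factor $a$ on the line and $b$ on the surface, (4.5) forces $a=Vt^{o(1)}$ and $b=t^{o(1)}$. Since $\frac d{dt}\ln(V/a)\ge\Delta$, we obtain (5.4) and (5.6) as before. Now $R=\pm2/b^2=O_*(1)$, ${\rm Ric}_{11}=0$ and $\Pi$ is constant. Hence $\dot\beta=VW_{11}=O_*(1)$. Equations (5.11) and (5.12) follow, and again contradict (2.5).

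Finally, suppose that a non-vacuum model of one of the kinds listed in the theorem below has a $C^0$ extension. By (i) we may assume, after reversing time if necessary, that the past boundary is non-empty. By (ii) the past end is incomplete, so Lemma 2.1 applies. One of (a) and (b) holds, and Lemma 4.1 gives (4.5). This has just been shown to be impossible.

**Theorem 5.1** *Let non-vacuum, locally homogeneous initial data for the Vlasov–Einstein system be given on $\Sigma$. Suppose that $\Sigma$ is compact, or that the symmetry is of Bianchi type I or of type (W), which includes the Kantowski–Sachs type. Then the maximal Cauchy development has no $C^0$ extension.*

Thus strong cosmic censorship holds in these classes in its $C^0$ form, and the only genericity condition needed is that matter be present.

The spread of momenta expressed by (2.5) is essential. The Bianchi I dust solutions [8] include

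$$g=-dt^2+a^2dx^2+(1+t)^{4/3}(dy^2+dz^2),\qquad a=t(1+t)^{-1/3},$$

on a torus, with density $1/(6\pi t(1+t))$. This has a curvature singularity. Following [4], put $\tau=\int_0^ta\,dt$ and $v=x+\int dt/a$. The first two terms of the metric become $a^2dv^2-2\,dv\,d\tau$, and $g$ extends continuously through $\tau=0$. The example realises (4.5), and it shows that the exponent in (5.12) is the critical one. Dust and collisionless matter therefore differ with regard to $C^0$ censorship.

## 6. Vacuum models

Consider a vacuum model with compact $\Sigma$ which has a $C^0$ extension. It will be shown to be locally rotationally symmetric, meaning that the lifted data have an isotropy group of positive dimension. In case (W) this is true by definition, so assume (A). As before we may suppose that the past boundary is non-empty. Then (4.5) holds in the left invariant frame, and (5.6) and (5.11) are valid.

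In vacuum the frame can be chosen so that $n={\rm diag}(n_1,n_2,n_3)$ and $h={\rm diag}(a_1^2,a_2^2,a_3^2)$ at all times [3]. Use this as the fixed frame. Let $a_1$ be the small scale factor, and drop the requirement $a_2\le a_3$. Put $K_i=\dot a_i/a_i$ and $N_i=n_ia_i^2/V$. Equation (5.11) says that $K_2+K_3=O_*(1)$, so

$$A:=a_2a_3=A_0+O_*(t),\qquad A_0>0.$$

By (5.7) the constraint (2.1) can be written

$$(K_2-K_3)^2+(N_2-N_3)^2=4K_1(K_2+K_3)+(K_2+K_3)^2+2N_1(N_2+N_3)-N_1^2.$$

The right hand side is $O_*(t^{-1})$. With $\psi=\ln(a_2/a_3)$ and $\chi=V\dot\psi$, this gives

$$\chi^2+(n_2a_2^2-n_3a_3^2)^2=O_*(t).\tag{6.1}$$

From (2.3) and (5.7),

$$V\dot\chi=-(n_2a_2^2-n_3a_3^2)(n_2a_2^2+n_3a_3^2-n_1a_1^2).\tag{6.2}$$

If $n_2=n_3=0$, then $\chi$ is constant, and it vanishes by (6.1). A constant rescaling of the frame then makes $a_2=a_3$.

Otherwise (4.5) and (6.1) force $n_2n_3>0$, and a constant rescaling makes $n_2=n_3$. Then $n_2a_2^2-n_3a_3^2=2n_2A\sinh\psi$, so $\psi^2=O_*(t)$. Equation (6.2) becomes

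$$V\dot\chi=-(\omega^2+O_*(t))\psi,\qquad\omega=2|n_2|A_0>0.$$

The energy $\mathcal E=\chi^2+\omega^2\psi^2$ therefore satisfies $|\dot{\mathcal E}|\le O_*(1)\,\mathcal E$. The coefficient is integrable and $\mathcal E\to0$ as $t\to0$, so $\mathcal E=0$ for small $t$ by Gronwall's inequality. Uniqueness for (6.2) gives $a_2=a_3$ for all $t$.

In both cases $n_2=n_3$ and $a_2=a_3$. The rotations of the plane spanned by the second and third frame vectors are then automorphisms of $\mathfrak g$ which preserve every $h(t)$.

**Theorem 6.1** *Suppose that the maximal Cauchy development of locally homogeneous vacuum data on a compact manifold has a $C^0$ extension. Then the data are locally rotationally symmetric. In particular, the development of left invariant vacuum data on $SU(2)$ has a $C^0$ extension if and only if it is the globally hyperbolic region of a Taub–NUT spacetime.*

The last assertion uses the classical facts that the locally rotationally symmetric vacuum solutions of type IX are the Taub solutions, and that these extend analytically on $S^3$ (see [2]). So for vacuum Bianchi IX models on $S^3$, continuous and analytic extendibility are equivalent. All the remaining (Mixmaster) solutions are $C^0$-inextendible, whether or not they have particle horizons.

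Apart from fixing the list of symmetry types, compactness was used only in the volume estimate leading to (4.1). It is left open whether it can be removed for all models of class A, and no claim is made about general non-compact models of class B.

## References

1. P. T. CHRUŚCIEL AND P. KLINGER, *J. Phys. Conf. Ser.* **968** (2018), 012003.
2. P. T. CHRUŚCIEL AND A. D. RENDALL, *Ann. Phys. (N.Y.)* **242** (1995), 349; gr-qc/9410040.
3. G. F. R. ELLIS AND M. A. H. MACCALLUM, *Commun. Math. Phys.* **12** (1969), 108.
4. G. J. GALLOWAY AND E. LING, *Ann. Henri Poincaré* **18** (2017), 3427.
5. G. J. GALLOWAY, E. LING AND J. SBIERSKI, *Commun. Math. Phys.* **359** (2018), 937.
6. B. E. GUNARA, Preprint arXiv:2607.14741 (2026).
7. B. E. GUNARA, Preprint arXiv:2609.11979 (2026).
8. O. HECKMANN AND E. SCHÜCKING, *in* 'Gravitation: an Introduction to Current Research' (L. Witten, Ed.), Wiley, New York, 1962.
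9. P. LE, Preprint arXiv:2508.03263 (2025).
10. E. LING, Preprint arXiv:2404.08257 (2024).
11. B. MIETHKE, Preprint arXiv:2408.05257 (2024).
12. D. MONTGOMERY AND L. ZIPPIN, 'Topological Transformation Groups,' Interscience, New York, 1955.
13. K. MOSANI, Preprint arXiv:2606.25755 (2026).
14. A. D. RENDALL, *Ann. Phys. (N.Y.)* **233** (1994), 82; gr-qc/9306011.
15. A. D. RENDALL, *Math. Proc. Camb. Phil. Soc.* **118** (1995), 511; gr-qc/9409009.
16. H. RINGSTRÖM, *Class. Quantum Grav.* **17** (2000), 713.
17. J. SBIERSKI, *J. Differential Geom.* **108** (2018), 319.
18. J. SBIERSKI, *J. Phys. Conf. Ser.* **968** (2018), 012012.
19. J. SBIERSKI, *Duke Math. J.* **171** (2022), 2881.
20. J. SBIERSKI, Preprint arXiv:2312.07443 (2023).
21. W. P. THURSTON, 'Three-Dimensional Geometry and Topology,' Vol. 1, Princeton University Press, Princeton, 1997.
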